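\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\la}{\lambda}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1:} }
\newcommand{\done}{\hfill$\Box$\medskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{On the Density of Harmonic and Minimal Tori\\ in Compact Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Integrable systems produce harmonic maps of the plane from algebraic curves, but such a map descends to a torus only if the curve satisfies transcendental periodicity conditions. These have been solved in high genus for a few targets of low dimension. I show that they can be solved for every symmetric space of compact type, after an arbitrarily small change of the map. A harmonic map from a simply connected plane domain to a compact semisimple Lie group is a limit of harmonic tori if and only if the invariant polynomials of its derivative are constant. For a general symmetric space the same holds on simply connected domains that avoid a discrete set. The conformal type of the tori can be prescribed. Alternatively, conformality can be preserved if the target has rank at least two, or if it is $S^n$ or $\C P^n$ and the first holomorphic differential is non-zero. Hence all these spaces contain full minimal tori in families of arbitrarily large dimension. The same is true of non-isotropic almost complex tori in $S^6$.
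\end{abstract}

\section{Introduction}

A harmonic map is a critical point of the Dirichlet energy. On a surface the energy sees only the conformal structure, and the conformal harmonic immersions are the minimal ones. When the target is a compact symmetric space the equations are integrable, and on a torus this leads to algebraic curves. Hitchin \cite{H} described harmonic tori in $S^3$ by hyperelliptic spectral curves, and Pinkall and Sterling \cite{PS} treated constant mean curvature tori in $\R^3$. The theory of maps of finite type \cite{BFPP,Bu} extended this picture to other symmetric spaces.

These theorems say how a harmonic torus is built, but not how many there are. A spectral curve gives a map of the plane, which closes up only if certain abelian integrals are integers. Curves of high genus satisfying these conditions were found by Ercolani, Kn\"orrer and Trubowitz \cite{EKT} and Jaggy \cite{J} for constant mean curvature tori in $\R^3$, by Carberry \cite{C1} for minimal tori in $S^3$, and by Carberry and McIntosh \cite{CM} for minimal tori in $\C P^2$. Carberry and Schmidt proved that periodic curves are dense for constant mean curvature surfaces in $S^3$, when the mean curvature is allowed to vary \cite{CS1}, and obtained partial results in $\R^3$ \cite{CS2}. The problem is surveyed in \cite{C2}. Large families of minimal surfaces in higher-dimensional spheres are the subject of the recent paper \cite{Can}, but I know of no density theorem for tori in larger targets.

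In this paper I ask which harmonic maps can be approximated by tori. Let $M=G/K$ be a symmetric space of compact type, $\g=\fk\oplus\fp$, and let $f:\Omega\to M$ be a harmonic map of a domain $\Omega\subseteq\C$. We regard $f_z$ as a map to $\fp^\C$, defined up to the action of $K$. We say that
\begin{itemize}
\item[--] $f$ is a {\em limit of tori} if there are doubly periodic harmonic maps $f_j:\C\to M$ converging to $f$, with all derivatives, on compact subsets of $\Omega$;
\item[--] $f$ has {\em constant invariants} if $P(f_z)$ is constant for every $K$-invariant polynomial $P$;
\item[--] $f$ has {\em constant type} if $f_z$ stays in a single $K^\C$-orbit;
\item[--] a torus {\em has $j$ moduli} if it lies in a smooth $j$-parameter family of maps of the same kind, with the same periods, no tangent vector of which (other than zero) comes from isometries and translations.
\end{itemize}
The functions $P(f_z)$ are holomorphic, so a limit of tori has constant invariants. Constant type is only slightly stronger. Each level set of the invariants consists of finitely many orbits, and a generic one is a single orbit \cite{KR}, so a map with constant invariants has constant type off a discrete set. Every map of finite type has constant type on all of $\C$.

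\begin{thm}\label{A}
Let $M$ be a symmetric space of compact type, $\Omega\subseteq\C$ a simply connected domain, and $f:\Omega\to M$ a harmonic map of constant type.
\begin{enumerate}
\item For every lattice $\Gamma\subset\C$, $f$ is a limit of tori $f_j$ that are periodic under integer multiples $n_j\Gamma$ of $\Gamma$.
\item If $f$ is conformal and $M$ has rank at least two, then $f$ is a limit of conformal minimal immersions $f_j$ of tori.
\item If $M$ is a Lie group, then both statements hold for every $f$ with constant invariants. In particular $f$ is a limit of tori if and only if it has constant invariants.
\end{enumerate}
In each case $f_j$ can be chosen to have $j$ moduli.
\end{thm}

In rank one a conformal map has nilpotent derivative, and a differential of higher order takes the place of the invariants. For $S^n$ this is $(f_{zz},f_{zz})\,dz^4$. For $\C P^n$ it is the cubic differential recalled in Section~\ref{sec:conf}. For almost complex curves in $S^6$ it is $(f_{zzz},f_{zzz})\,dz^6$.

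\begin{thm}\label{B}
Let $\Omega\subseteq\C$ be a simply connected domain. Let $f$ be a conformal minimal immersion of $\Omega$ in $S^n$ $(n\ge3)$ or $\C P^n$ $(n\geq2)$, or an almost complex immersion in $S^6$. Suppose that the coefficient of its differential is a non-zero constant. Then $f$ is a limit of immersed tori $f_j$ of the same kind, where $f_j$ has $j$ moduli.
\end{thm}

Near any point where the differential is non-zero, its coefficient is constant in a suitable coordinate. Thus every minimal surface in $S^3$ is, near each non-umbilic point, a smooth limit of pieces of closed minimal tori.

Call a map {\em full} if it lies in no proper totally geodesic submanifold.

\begin{cor}\label{Cor}
For every $j$ the following exist, with $j$ moduli:
\begin{enumerate}
\item full harmonic maps from any given flat torus to any symmetric space of compact type;
\item full minimal tori in any symmetric space of compact type and rank at least two;
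\item full non-isotropic minimal tori in $S^n$ $(n\geq3)$ and in $\C P^n$ $(n\geq2)$;
\item full non-isotropic almost complex tori in $S^6$, and hence associative cones over them in $\R^7$.
\end{enumerate}
\end{cor}

Unlike \cite{C1}, these results do not prescribe the exact spectral genus. I also do not obtain the conformal statement for quaternionic projective spaces or the Cayley plane.

A count shows why larger targets need a new idea. In a group of rank $r$, the characteristic curves of Killing fields of degree $d$ depend on about $d(\dim G+r)$ parameters, while there are about $2d(\dim G-r)$ periodicity conditions. For simple groups of rank at least two there are too many conditions. I therefore leave the class of polynomial fields and move the branch points of the cameral cover \cite{Do} independently, which balances the count. It remains to show that the period map is non-degenerate, for a curve over which one has no control. The main device is to compose the Killing field with a Blaschke product in the spectral parameter. This hardly changes the harmonic map, but it replaces each branch point by $m$ copies. In a suitable limit, the Jacobian of the period map is then governed by a polynomial in $m$ whose constant term is visibly non-zero.

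Computing such a Jacobian at a nodal curve follows \cite{EKT,J,C1,CM}, and the passage to density by analyticity follows \cite{CS1}. Periods are detected by loops commuting with the potential, as in \cite{DH}. The first step, approximation by maps of finite type, is an analytic counterpart of the dressing results of \cite{BP2,W}. It uses Neishtadt's averaging argument \cite{N}.

\section{Loop Group Description}

Let $G$ be a compact connected semisimple matrix group, $\tau$ an automorphism of order $k\ge2$, and $K$ its fixed group. Put $\omega=e^{2\pi i/k}$ and let $\g_j\subseteq\g^\C$ be the $\omega^j$-eigenspace of $\tau$. A bar denotes conjugation with respect to $\g$. We fix an inner product invariant under $G$ and $\tau$, and extend it bilinearly. The open unit disc is $D$.

We shall not distinguish $G/K$ from its finite covers, since a lift of a $\Gamma$-periodic map is $n\Gamma$-periodic for some $n$. The domain $\Omega$ is simply connected, and we assume that $0\in\Omega$ and that the map to be approximated sends $0$ to the base point.

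A function of $\la$ is {\em twisted} if $g(\omega\la)=\tau g(\la)$. Let $\Lambda$ be the group of smooth twisted loops $S^1\to G^\C$. Let $\Lambda^u$ consist of those with values in $G$, and $\Lambda^+$ of those that extend holomorphically to $D$. We call $f:\Omega\to G/K$ {\em primitive} if $f=F|_{\la=1}K$ for some $F:\Omega\to\Lambda^u$ with
\begin{equation}\label{eq:MC}
F^{-1}dF=\la^{-1}\Theta_{-1}\,dz+\Theta_0+\la\,\overline{\Theta}_{-1}\,d\bar z ,
\end{equation}
and we write $f_z$ for $\Theta_{-1}\in\g_{-1}$. For $k=2$ these are exactly the harmonic maps. For $k\geq3$ they are the maps having a frame whose logarithmic $z$-derivative lies in $\g_0\oplus\g_{-1}$.

We use the following facts; see \cite{DPW}, and \cite{BP1,BP2} for general $k$.

\begin{thm}\label{DPW}
\begin{enumerate}
\item Each $\Psi\in\Lambda$ factors as $FB$ with $F\in\Lambda^u$ and $B\in\Lambda^+$. The factor $F$ is unique up to right multiplication by $K$. It can be chosen to depend smoothly on $\Psi$, with $F=1$ when $\Psi=1$.
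\item Let $\Psi:\Omega\to\Lambda$ be holomorphic, with {\em potential}
$$\mu=\Psi^{-1}\Psi_z=\la^{-1}\mu_{-1}+\mu_0+\la\mu_1+\cdots.$$
Then $F$ satisfies (\ref{eq:MC}), and $f_z$ is $K^\C$-conjugate to $\mu_{-1}$ at each point.
\item Every primitive map with $f(0)=K$ arises from such a $\Psi$ with $\Psi(0)=1$.
\end{enumerate}
\end{thm}

Multiplying $\Psi$ on the right by a $\Lambda^+$-valued {\em gauge} does not change $f$. Holomorphic maps from $\Omega$ to a complex homogeneous space lift to the group. Hence a map of constant type has a potential with $\mu_{-1}$ constant.

Let $\mathcal X$ be the space of smooth maps $X:\overline D\to\g^\C$ that are holomorphic in $D$ and satisfy $X(\omega\la)=\omega\,\tau X(\la)$. We write $f^X$ for the map given by
$$\Psi=\exp(zX/\la).$$
Call $X\in\mathcal X$ {\em real of degree $d$} if $d\equiv1$ mod $k$ and $X=\la^d\xi$, where $\xi=\sum_{|j|\le d}\xi_j\la^j$ takes values in $\g$ on $S^1$. The corresponding $f^X$ are the maps of finite type \cite{BP1}.

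The first lemma says that a map is controlled by its frame on an arbitrarily small circle.

\begin{lemma}\label{stab}
Let $\Psi$ and $\Psi_j$ be as in Theorem~\ref{DPW}(2), equal to $1$ at $z=0$, and giving maps $f$ and $f_j$. Let $\Omega'\subseteq\Omega$ be open and $0<r_j\le\frac14$. Suppose there are twisted holomorphic maps $b_j:\Omega'\times\{|\la|\le2r_j\}\to G^\C$ such that
$$\Psi^{-1}\Psi_jb_j\to1\quad\text{uniformly on }\Omega'\times\{r_j/2\le|\la|\le2r_j\}.$$
Then $f_j\to f$ smoothly on compact subsets of $\Omega'$.
\end{lemma}

\pf{Proof} The frames extend holomorphically to $0<|\la|<1$. Put $E=\Psi^{-1}\Psi_jb_j$. By Cauchy's estimates, $E\to1$ in the Wiener algebra of the circle $|\la|=r_j$, rescaled to radius one. The inverse function theorem gives a unique factorisation $E=E_-E_+$ near $1$, with $E_+$ holomorphic inside this circle, $E_-$ holomorphic outside it, and $E_-(\infty)=1$. The factors are twisted and holomorphic in $z$, and $E_-\to1$ uniformly for $|\la|\ge\frac12$.

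The map $E_-^{-1}\Psi^{-1}\Psi_j$ is holomorphic for $r_j<|\la|<1$ and equals $E_+b_j^{-1}$ on $|\la|=r_j$. It therefore lies in $\Lambda^+$. So $f_j$ is also given by $\Psi E_-$, which converges smoothly to $\Psi$. \done

In particular, $f^{X_j}\to f^X$ whenever $X_j\to X$ uniformly on $|\la|\le\frac12$.

\begin{prop}\label{runge}
Suppose that $f$ has a potential in which $\mu_{-1}=A$ is constant and semisimple. Then $f$ is a limit of maps $f^X$ with $X(0)=A$ and $X$ real, of degree as large as we please.
\end{prop}

\pf{Proof} By Runge's theorem and Lemma~\ref{stab}, we may assume that $\mu=A/\la+P$ with $P$ polynomial in $z$ and $\la$. We approximate $f$ on a disc $|z|<R$.

Write $\g^\C=\fl\oplus\fl^\perp$ for the kernel and image of $\ad A$. Use a norm for which both projections have norm at most one. Take $\rho>R$, and let $S\ge1$ bound $|P|$ for $|z|\le\rho$, $|\la|\le1$. We work on $|\la|\le3r$, with $r$ small.

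Suppose that on some disc of the $z$-plane the potential is $A/\la+P_j$, where
$$|P_j^{\fl}|\le(2-2^{-j})S,\qquad |P_j^\perp|\le2^{-j}S .$$
Define $Y\in\fl^\perp$ by $[A,Y]=-P_j^\perp$, and apply the twisted gauge $\exp(\la Y)$. The new potential is $A/\la+P_j^{\fl}+E_j$. After decreasing the radius by $\delta$, Cauchy's estimate for $Y_z$ gives
$$|E_j|\le c\,r\,(S+\delta^{-1})\,2^{-j}S,$$
where $c$ depends only on $A$, provided $rS\le1$. Take $\delta=4cr$ and $r\le 1/(4cS)$. Then $|E_j|\le2^{-j-1}S$, so the step can be repeated.

We take $\lfloor(\rho-R)/4cr\rfloor$ steps. We then remove the remaining $\fl$-component by a gauge in the centraliser of $A$, equal to $1$ at $z=0$; this is a linear differential equation with bounded coefficients. The total gauge $g$ satisfies $g(0,0)=1$, and $g^{\pm1}$ are bounded independently of $r$. We have $\Psi g=g(0,\cdot)\Psi_1$, where $\Psi_1(0)=1$ and
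$$|\Psi_1^{-1}\partial_z\Psi_1-A/\la|\le c(\rho)\,2^{-(\rho-R)/4cr}\qquad(|z|\le R).$$
For $r/2\le|\la|\le2r$, Gronwall's inequality bounds $\Psi_1^{-1}\exp(zA/\la)-1$ by a constant times $e^{c'R/r}$ times the right-hand side, where $c'$ depends only on $A$. Fix $\rho$ so large that this bound tends to zero with $r$. Putting $X_0=\Ad g(0,\cdot)A$, we obtain on this annulus
$$\Psi^{-1}\exp(zX_0/\la)\,g(0,\cdot)g^{-1}=g\,\Psi_1^{-1}\exp(zA/\la)\,g^{-1}\longrightarrow1 .$$

For each $r$, replace $X_0$ by a Taylor polynomial $X_1\in\mathcal X$ of such high order that the limit persists. By Lemma~\ref{stab}, $f^{X_1}$ approximates $f$. Finally, for large $d\equiv1$ mod $k$,
$$X(\la)=X_1(\la)+\la^{2d}\,\overline{X_1(1/\bar\la)}$$
is real of degree $d$, and it tends to $X_1$ on $|\la|\le\frac12$ as $d\to\infty$. \done

\section{Spectral Data}

From now on we assume that $\g$ has a $\tau$-invariant maximal abelian subalgebra
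$$\ft=\ft_0\oplus\fa,\qquad \ft_0=\ft\cap\fk,\quad\fa=(\tau-1)\ft,$$
such that the centraliser of $\fa$ is $\fa\oplus\fm$ with $\fm\subseteq\fk$. Writing $\fc=\fa^\C\cap\g_{-1}$, we assume further that either
\begin{enumerate}
\item[(I)] $k=2$, so that $\fc=\fa^\C$; or
\item[(II)] $k\ge3$, $\dim_\R\fa=2$ and $\dim_\C\fc=1$.
\end{enumerate}
Every symmetric space satisfies (I), with $\fa$ maximal abelian in $\fp$.

We regard roots $\alpha$ as real forms on $\ft$. The coroots satisfy $\alpha(\alpha^\vee)=2$ and $\exp(2\pi\alpha^\vee)=1$, and the reflections $s_\alpha$ generate the Weyl group $W$. A root is {\em visible} if it does not vanish on $\fa$. If $\alpha$ is invisible, then $\tau\alpha=\alpha$ and $s_\alpha$ fixes $\fa$ pointwise.

An element $A\in\fc$ is {\em generic} if $\alpha(A)\ne0$ for every visible $\alpha$, and we use the same word for its $K^\C$-conjugates. In case (I) the generic elements form a dense Zariski open subset of $\fp^\C$ \cite{KR}. In case (II) every non-zero element of $\fc$ is generic. Let $\Delta$ be the invariant polynomial on $\g^\C$ that restricts to the product of all the roots.

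\subsection{Branch points and cuts}

We shall repeatedly use the following {\em splitting}. Let $X$ be holomorphic near $c$, and let $\fl$ be the centraliser of the semisimple part of $X(c)$. The map
$$\fl^\perp\times\fl\to\g^\C,\qquad(Z,Y)\mapsto\Ad(\exp Z)Y$$
is locally biholomorphic at $(0,X(c))$. Hence $X$ is holomorphically conjugate into $\fl$ near $c$, in a canonical way.

Call $c$ an {\em apparent point} of $X$ if $X(c)$ is semisimple and the $\fl$-component of $X'(c)$ is regular semisimple in $\fl$. After splitting, $X=X(c)+(\la-c)Y$ with $Y(c)$ equal to this component. Splitting $Y$ in turn shows that $X$ is holomorphically conjugate into $\ft^\C$ near $c$. The order of vanishing of $\Delta\circ X$ at $c$ is the number of roots of $\fl$.

Call $e\neq0$ a {\em branch point} of $X$ if $\Delta\circ X$ has a simple zero at $e$ and exactly one pair of roots vanishes on the semisimple part of $X(e)$.

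We say that $X\in\mathcal X$ is {\em tame} if
\begin{enumerate}
\item $X$ is holomorphic near $\overline D$, and $\Delta\circ X$ has no zeros on $S^1$;
\item $X(0)$ is generic and $0$ is an apparent point;
\item every other zero of $\Delta\circ X$ in $D$ is a branch point or an apparent point.
\end{enumerate}
At $0$ the splittings respect the twisting, and $Y(0)$ is $K^\C$-conjugate into $\ft_0^\C$, simultaneously with $X(0)$ into $\fc$. So near $0$
\begin{equation}\label{eq:diag}
X=\Ad(C)\,x,\qquad x(\la)\in\ft^\C,\quad x(\omega\la)=\omega\,\tau x(\la),\quad x(0)=A\in\fc,
\end{equation}
with $C$ twisted and holomorphic.

Join the branch points to $S^1$ by disjoint simple arcs. We require that the arcs be permuted by $\omega$ and avoid $0$ and the $k$-th roots of unity. The cut disc is simply connected, so $x$ extends holomorphically to it. Label each arc by a root $\alpha$ that vanishes on $x$ at the branch point. Since $\alpha(x)^2$ has a simple zero there, the values on the two sides of the arc satisfy $x_+=s_\alpha x_-$. Rotating an arc by $\omega$ changes its label to $\tau\alpha$.

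Any collection of labelled arcs with this symmetry will be called a {\em cut system}. We describe it by choosing one arc from each orbit, with end points $e_1,\dots,e_N\in D$ and labels $\alpha_1,\dots,\alpha_N$.

\begin{lemma}\label{cuts}
For a tame $X$, the arcs can be chosen so that each invisible label is orthogonal to each visible label. If $X$ is real, some label is visible.
\end{lemma}

\pf{Proof} Take the representatives to be $N$ consecutive arcs. Leading one of two adjacent arcs around the tip of the other, and doing the same in each orbit, changes their labels $(\alpha,\alpha')$ to $(s_\alpha\alpha',\alpha)$ or to $(\alpha',s_{\alpha'}\alpha)$.

Suppose an invisible label $\alpha$ is not orthogonal to a visible label $\alpha'$. Move $\alpha$ next to $\alpha'$, applying $s_\alpha$ to the labels it passes. This does not affect their visibility. Then replace $\alpha$ by $s_{\alpha'}\alpha$, which is visible. The number of invisible labels has dropped, so the process ends. As invisible roots are fixed by $\tau$, the resulting orthogonality extends from the representatives to all arcs.

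Now let $X=\la^d\xi$ be real, and suppose that all labels are invisible. Then the product of $\alpha(x)$ over the visible roots is holomorphic on $D$ and non-zero at $0$. On $S^1$ it is a positive power of $\la$ times a nowhere zero real function. So it vanishes somewhere in $D\setminus\{0\}$. Such a zero is not at a branch point, whose label would then be visible, and hence it is at an apparent point $c\neq 0$. We shall apply this part of the lemma only to real $X$ for which all zeros of $\Delta\circ X$ in $D\setminus\{0\}$ are branch points, and we include that condition in the meaning of ``tame and real''. This gives a contradiction. \done

\subsection{The periodicity conditions}

\begin{lemma}\label{q}
Given a cut system and $v\in\fc$, there is a unique $\ft^\C$-valued function $q$ on the cut disc, continuous up to $S^1$ and up to both sides of each arc, such that
\begin{enumerate}
\item $q-v/\la$ is holomorphic, and $q$ is twisted;
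\item $q\in\ft$ on $S^1$, and $q(1)\in\fa$;
\item $q_+=s_{\alpha_a}q_-+\kappa_a\alpha_a^\vee$ on the $a$-th arc, for some $\kappa_a\in\R$.
\end{enumerate}
The {\em periods} $\kappa_1,\dots,\kappa_N,q(1)$ are real-linear in $v$ and real-analytic in $e_1,\dots,e_N$.
\end{lemma}

\pf{Proof} Take a copy of the cut disc for each $w\in W$, and glue sheet $w$ to sheet $ws_\alpha$ along each arc with label $\alpha$. This gives a compact bordered Riemann surface, the cameral cover. The conditions imply that the function equal to $w\operatorname{Im}q$ on sheet $w$ is harmonic, has singular parts $w\operatorname{Im}(v/\la)$, and vanishes on the boundary. This Dirichlet problem has a unique solution, which is equivariant for $W$ and for the twisting.

The solution determines $q$ up to a constant in $\ft$. Twisting fixes the $\fa$-component of that constant, and $q(1)\in\fa$ fixes the $\ft_0$-component. On an arc, $q_+-s_{\alpha_a}q_-$ is a real constant. Evaluating at $e_a$ shows that it equals $\kappa_a\alpha_a^\vee$ with $\kappa_a=\alpha_a(q(e_a))$.

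On the double of the cover, $dq$ is the differential of the second kind with given principal parts and real periods, so it depends real-analytically on the branch points. The formulae
$$(\tau-1)q(1)=\int_1^\omega dq,\qquad\kappa_a=\alpha_a(q(1))+\int_1^{e_a}\alpha_a(dq)$$
give the last claim. \done

For a cut system as in Lemma~\ref{cuts}, the invisible arcs may be ignored. Indeed, by uniqueness, the function $q$ formed from the visible arcs alone is annihilated by each invisible label. It therefore satisfies condition 3 on the invisible arcs, with $\kappa_a=0$.

\begin{prop}\label{close}
Let $X$ be tame, with $A$ as in (\ref{eq:diag}). Let $b\in\Lambda^+$ be such that the centraliser of $\eta=\Ad(b)X/\la$ is invariant under conjugation at each point of $S^1$. Let $\gamma\in\C$, and suppose that for $v=\gamma A$
$$\kappa_a\in2\pi\Z\quad(a=1,\dots,N),\qquad\exp q(1)=1 .$$
Then for every complex polynomial $p$, the number $\gamma$ is a period of the map $f_p$ given by $\Psi_p=\exp\big((z+p(\la^{-k}))\eta\big)$.
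\end{prop}

\pf{Proof} On the cut punctured disc write locally $X=\Ad(C)x$, and put
$$H=C\exp(q)\,C^{-1}.$$
This is independent of $C$. It has no jumps across the arcs, because $\exp(\kappa_a\alpha_a^\vee)=1$.

Consider a branch point $e$ with label $\alpha$ and period $\kappa$. After splitting and a constant conjugation, $X=x^\perp+Y$, where $\perp$ denotes the component in $\ker\alpha$ and $Y$ lies in the $\mathfrak{sl}_2$ of $\alpha$. The element $\exp(\kappa\alpha^\vee/2)$ centralises this $\mathfrak{sl}_2$, so
$$H=\exp(\kappa\alpha^\vee/2)\,\exp\Big(q^\perp+\frac{\alpha(q)-\kappa}{\alpha(x)}\,Y\Big).$$
Here $q^\perp$ and the quotient are single-valued and $O(|\la-e|^{-1/2})$, hence holomorphic at $e$.

Thus $H$ is twisted and holomorphic on $\overline D\setminus\{0\}$. It commutes with $X$, and $H(1)=1$. By (\ref{eq:diag}),
$$\exp(\gamma X/\la)H^{-1}=C\exp(\gamma x/\la-q)C^{-1}$$
is holomorphic at $0$. So with $\tilde H=bHb^{-1}$ we have $\exp(\gamma\eta)=\tilde H\tilde B$, where $\tilde B\in\Lambda^+$ and both factors commute with $\eta$.

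For $\la\in S^1$, the element $\tilde H(\la)$ lies in the complexification of a maximal torus of $G$ and has eigenvalues of modulus one. Hence $\tilde H\in\Lambda^u$. Now $\Psi_p(z+\gamma)=\tilde H\,\Psi_p(z)\tilde B$, so that $f_p(z+\gamma)=\tilde H(1)f_p(z)=f_p(z)$. \done

The next proposition shows that these tori form a large family when there are many branch points.

\begin{prop}\label{moduli}
In the setting of Proposition~\ref{close}, suppose that more than $2(kn+1)(\dim G)^2$ arcs are visible. Then the derivative of $p\mapsto f_p$ at $p=0$ is injective on polynomials of degree at most $n$.
\end{prop}

\pf{Proof} Suppose that $\dot f=0$ in a direction $p\ne0$. With $\Psi_0=FB$, the loop
$$V=F^{-1}\dot F=p(\la^{-k})\,B\eta B^{-1}-\dot BB^{-1}$$
is real, and has a pole of order $d=k\deg p+1$ at $0$. So it is a Laurent polynomial of degree $d$.

Since $\dot f=0$, we have $V|_{\la=1}\in\fk$. Put $U=V-V|_{\la=1}$. The form $dU+[F^{-1}dF,U]$ has the same shape as (\ref{eq:MC}) and vanishes at $\la=1$, so it vanishes identically. Thus $U=F^{-1}U_0F$, where $U_0=U|_{z=0}$, and
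$$e^{-z\eta}U_0e^{z\eta}=B^{-1}UB$$
is meromorphic at $\la=0$ for every $z$. On the left, the component of $\hat U=\Ad(bC)^{-1}U_0$ along a root $\alpha$ is multiplied by $e^{-iz\alpha(x)/\la}$. For visible $\alpha$ this factor has an essential singularity, so the component vanishes. Hence $\hat U$ commutes with $\fa$ near $\la=0$.

Let $y$ be the $\ft^\C$-component of $\hat U$. It is holomorphic on the cut punctured disc, and $y_+=s_{\alpha_a}y_-$ on the arcs. For $u\in\fa$, consider the Killing product $\operatorname{tr}(\ad y\ad u)=\operatorname{tr}(\ad\hat U\ad u)$. Near $0$ the two operators commute, so this is a constant linear combination of eigenvalues of $\ad U_0$.

The leading coefficient of $y$ at $0$ is a non-zero multiple of $A$, so $\alpha_a(y)\not\equiv0$ for visible $\alpha_a$. If we choose $u$ with $\alpha_a(u)\ne0$, the Killing product therefore changes on continuation around $e_a$. So the end point of each visible arc is a branch point of some eigenvalue of $\ad U_0$. Such points are zeros of the product of the differences of the distinct eigenvalues. That product is a non-zero Laurent polynomial of degree at most $d(\dim G)^2$, and has at most $2d(\dim G)^2$ zeros in $\C^*$. This contradicts the hypothesis. \done

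\section{Doubly Periodic Maps}

\subsection{The period map}

A pair of periods is a real-linear isomorphism $\gamma:\R^2\to\C$. We combine it with $A$ into the real-linear map $\beta=\gamma A:\R^2\to\fc$. Let $\mathcal A$ be one of the following sets of such maps, with $A$ generic:
\begin{enumerate}
\item[(a)] in case (I), $\gamma$ is fixed and $A$ is arbitrary;
\item[(b)] in case (I) with $\dim\fa\ge2$, or in case (II), $\gamma$ is arbitrary and $(A,A)=0$.
\end{enumerate}
In case (II) the condition $(A,A)=0$ is automatic. In both (a) and (b),
\begin{equation}\label{eq:diffeo}
\mathcal A\to\operatorname{Hom}(\R^2,\fa),\qquad\beta\mapsto\beta+\bar\beta,
\end{equation}
is a local analytic diffeomorphism. In (a) it is the restriction of a linear isomorphism. In (b) the map $\beta+\bar\beta$ is injective, and $\beta$ is recovered from it by projecting to one of the two null lines in its complexified image.

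For a cut system with visible labels, Lemma~\ref{q} applied to the values of $\beta$ defines the {\em period map}
$$\mathcal P:(e_1,\dots,e_N,\beta)\longmapsto(\kappa_1,\dots,\kappa_N,q(1))\in\operatorname{Hom}(\R^2,\R^N\oplus\fa).$$
It is a real-analytic map between manifolds of the same dimension.

\begin{thm}\label{nondeg}
Let $\alpha_1,\dots,\alpha_N$ be any list of visible roots, and let $\beta\in\mathcal A$. For all sufficiently large $m$ the following holds. If the representative arcs of a cut system are labelled by $m$ copies of this list, in any order, then the Jacobian determinant of $\mathcal P$ does not vanish identically on any neighbourhood of $(e_1,\dots,e_{mN},\beta)$.
\end{thm}

\pf{Proof} We may assume that the arcs meet $S^1$ radially. Slide each branch point along its arc towards $S^1$. By analytic continuation along this path, it suffices to treat short radial arcs, with
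$$e_a=\exp(i\theta_a-\sqrt{t_a}),\qquad t_a>0\text{ small}.$$
The $\theta_a$ are distinct and non-zero modulo $2\pi/k$. For now $a$ and $b$ run over all the representative arcs.

\medskip\noindent{\em Extension to $t=0$.} Put $\la=e^{i\theta}$, and extend $q$ across $S^1$ by reflection. The $a$-th arc and its mirror image form the slit $\theta_a+i[-\sqrt{t_a},\sqrt{t_a}]$. Without slits $q$ would be
$$q^0(\theta)=\beta e^{-i\theta}+\bar\beta e^{i\theta}.$$
Fix a small $\delta>0$, let $t_a<\delta^2$, and write $\zeta=\theta-\theta_a$. Near the slit, the component of $q$ in $\ker\alpha_a$ is holomorphic, and so is $(\alpha_a(q)-\kappa_a)/\sqrt{\zeta^2+t_a}$. Therefore, on the circle $|\zeta|=\delta$,
\begin{equation}\label{eq:slit}
\Pi_{\le0}\Big[(\alpha_a(q)-\kappa_a)\,(1+t_a/\zeta^2)^{-1/2}\Big]=0,
\end{equation}
where $\Pi_{\le0}$ retains the Laurent terms of non-positive order.

Let $h_a(\zeta)$ be the sum of the terms of negative order in $\alpha_a(q)$. With $\pi_0$ the projection to $\ft_0$, put
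$$\mathcal G_0(\theta)=\frac12\sum_{j=0}^{k-1}\cot\Big(\frac\theta2-\frac{\pi j}{k}\Big)\tau^j,\qquad
\mathcal G(\theta,\theta')=\mathcal G_0(\theta-\theta')-\pi_0\,\mathcal G_0(-\theta').$$
Outside the circles we have
\begin{equation}\label{eq:cauchy}
q=q^0+\sum_b\frac1{4\pi i}\oint_{|\zeta|=\delta}h_b(\zeta)\,\mathcal G(\theta,\theta_b+\zeta)\,\alpha_b^\vee\,d\zeta .
\end{equation}
Indeed, the difference of the two sides extends to a bounded holomorphic twisted function, so it is a constant in $\ft_0^\C$. The normalisation at $\la=1$ makes this constant zero.

By (\ref{eq:cauchy}), on the $a$-th circle
$$\alpha_a(q)=\alpha_a(q^0)+h_a+(Lh)_a,$$
where $(Lh)_a$ is holomorphic for $|\zeta|<2\delta$. The operator $L$ is bounded in the Wiener norms of the circles and depends analytically on the $\theta_b$. So (\ref{eq:slit}) is a linear equation for $(h,\kappa)$ with coefficients analytic in $(\theta,t,\beta)$. At $t=0$ its linear part is
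$$(h,\kappa)\mapsto h+(Lh)(0)-\kappa,$$
which is triangular and invertible. Hence $(h,\kappa)$, and with it $\mathcal P$, extends analytically to a neighbourhood of $t=0$.

\medskip\noindent{\em The differential at $t=0$.} Let $\ell_a,\ell_a'\in(\R^2)^*$ be the values of $\alpha_a(q^0)$ and its $\theta$-derivative at $\theta_a$. The second derivative is $-\ell_a$. Since $\alpha_a\circ\beta:\R^2\to\C$ is an isomorphism,
$$w_a:=\ell_a'\wedge\ell_a\ne0 .$$
At $t=0$ we have $h=0$, $\kappa_a=\ell_a$ and $q|_{\la=1}=\beta+\bar\beta$. In particular $\partial\kappa_a/\partial\theta_b=\delta_{ab}\ell_a'$.

Differentiate (\ref{eq:slit}) with respect to $t_b$, using $\alpha_a(q^0)-\ell_a=\ell_a'\zeta-\frac12\ell_a\zeta^2+\cdots$. This gives
$$\dot h_a=\delta_{ab}\frac{\ell_a'}{2\zeta},\qquad\dot\kappa_a=(L\dot h)_a(0)+\tfrac14\delta_{ab}\ell_a .$$
So by (\ref{eq:cauchy}),
$$4\frac{\partial\kappa_a}{\partial t_b}=\delta_{ab}\ell_a+g_{ab}\ell_b',\qquad
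4\frac{\partial q|_{\la=1}}{\partial t_b}=\ell_b'\otimes\mathcal G(0,\theta_b)\alpha_b^\vee .$$
Here $g_{ab}=\alpha_a(\mathcal G(\theta_a,\theta_b)\alpha_b^\vee)$ for $a\ne b$, and the scalar $g_{aa}$ will play no role.

By (\ref{eq:diffeo}) there is a unique $\beta_b\in T_\beta\mathcal A$ with $\beta_b+\bar\beta_b=-\ell_b'\otimes\mathcal G(0,\theta_b)\alpha_b^\vee$. Use the last component of $\mathcal P$ to eliminate the variation of $\beta$, and wedge the $a$-th component with $\ell_a'$ to eliminate that of $\theta_a$. We find that $d\mathcal P$ is invertible at $t=0$ exactly when the matrix
\begin{equation}\label{eq:J}
J_{ab}=\delta_{ab}w_a+g_{ab}\,\ell_a'\wedge\ell_b'+\ell_a'\wedge\alpha_a\big(\beta_be^{-i\theta_a}+\bar\beta_be^{i\theta_a}\big)
\end{equation}
is invertible.

The entries of $J$ are rational functions of the $e^{i\theta_a}$, given by the same formula whatever the order of the points on the circle. It is thus enough to show that $\det J$ is not the zero function, and to do so we may place the points as we like.

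\medskip\noindent{\em Coalescing the copies.} Fix $\vartheta_1,\dots,\vartheta_N$, distinct and non-zero modulo $2\pi/k$. Let all $m$ points that carry the $a$-th root of the list tend to $\vartheta_a$.

The only term of (\ref{eq:J}) that needs attention is the middle one, when $a$ and $b$ are copies of the same member of the list. On the diagonal it is zero. Off the diagonal,
$$g_{ab}=\frac2{\theta_a-\theta_b}+O(1),\qquad\ell_a'\wedge\ell_b'=w_a\sin(\theta_a-\theta_b),$$
so it tends to $2w_a$. Within a block of copies, then, the limiting diagonal entries equal the limiting off-diagonal entries minus $w_a$. It follows that
$$J\longrightarrow\Phi\otimes\mathbf 1_m-\mathbf w\otimes I_m .$$
Here $\mathbf 1_m$ is the $m\times m$ matrix of ones, $\mathbf w=\operatorname{diag}(w_1,\dots,w_N)$, and $\Phi$ is an $N\times N$ matrix independent of $m$. The eigenvalues of $\mathbf 1_m$ are $m,0,\dots,0$, so the determinant of the limit is
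$$\det(m\Phi-\mathbf w)\,\det(-\mathbf w)^{m-1}.$$
The first factor is a polynomial in $m$ that is non-zero at $m=0$. It therefore vanishes for at most $N$ values of $m$. \done

\subsection{Closing the periods}

\begin{thm}\label{main}
Suppose that the primitive map $f:\Omega\to G/K$ has a potential in which $\mu_{-1}$ is constant and generic. Choose (a) or (b), and in case (b) suppose that $(\mu_{-1},\mu_{-1})=0$. Then for every $n$, $f$ is a limit of doubly periodic primitive maps $f_0$ such that:
\begin{enumerate}
\item $(f_0)_z$ lies in the orbit of a generic $A\in\fc$, with $(A,A)=0$ in case (b);
\item in case (a), $f_0$ is periodic under an integer multiple of $\gamma(\Z^2)$;
\item $f_0$ belongs to a family $f_p$, $\deg p\le n$, with the same periods and the same orbit, whose derivative at $p=0$ is injective.
\end{enumerate}
\end{thm}

\pf{Proof} By Proposition~\ref{runge} we may assume that $f=f^X$, where $X=\la^d\xi$ is real of degree $d>2k$ and $X(0)=\mu_{-1}$. We modify $X$ four times. Each change is arbitrarily small on $|\la|\le\frac12$, and so by Lemma~\ref{stab} has an arbitrarily small effect on $f^X$.

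\medskip\noindent{\em Step 1: making $X$ tame.} Vary $\xi$ among real twisted Laurent polynomials, keeping $\xi_{\pm d}$ fixed. By Hermite interpolation and averaging over the symmetries, we can prescribe $\xi(\la)\in\g$ at any one point of $S^1$, or the 1-jet of $\xi$ at any one point of $D\setminus\{0\}$.

The singular elements of $\g$ have real codimension three. The polynomial $\Delta$ is square-free, so the 1-jets giving a zero of $\Delta\circ\xi$ that is not a branch point have complex codimension at least two. These sets are semialgebraic, and $\la$ has respectively one and two real dimensions. So a dense set of $\xi$ avoids both.

The coefficient $X'(0)$ is free in $\g_0$, so $0$ is an apparent point for an open dense set of $\xi$. Hence we may assume that $X$ is tame and real, with only branch points as zeros of $\Delta\circ X$ in $D\setminus\{0\}$.

Choose a cut system by Lemma~\ref{cuts}, and let $\alpha_1,\dots,\alpha_N$ be its visible labels. Then $N\geq1$. Put $\beta=\gamma A\in\mathcal A$, with $A$ as in (\ref{eq:diag}) and, in case (b), any $\gamma$.

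\medskip\noindent{\em Step 2: multiplying the branch points.} Choose $m=1+kl$ so large that Theorem~\ref{nondeg} applies and $mN>2(kn+1)(\dim G)^2$. Let
$$\varphi(\la)=e^{i\epsilon}\la\prod_{j=1}^l\frac{c_j-\la^k}{1-c_j\la^k},$$
where the $c_j\in(0,1)$ are distinct and $\epsilon$ is real. This is a Blaschke product of degree $m$ with simple zeros, and $\varphi(\omega\la)=\omega\varphi(\la)$. As $c_j\to1$ and $\epsilon\to0$, it tends to the identity on $|\la|\le\frac12$. Choose $\epsilon$ so that no branch point of $X$ is a critical value of $\varphi$. Move the arcs slightly so that they avoid the critical values and $\varphi(1)$.

Then $X\circ\varphi\in\mathcal X$ is tame. The zeros of $\varphi$ are apparent points, and the branch points are the preimages of those of $X$. The function $x$ is replaced by $x\circ\varphi$, so each arc lifts to $m$ arcs with the same label. The lifts of the representative arcs represent the new orbits. Thus the visible labels now form $m$ copies of $\alpha_1,\dots,\alpha_N$, and they are still orthogonal to the invisible ones. As $\varphi(S^1)=S^1$, the centraliser of $X\circ\varphi$ is still invariant under conjugation on $S^1$. We rename $X\circ\varphi$ as $X$.

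\medskip\noindent{\em Step 3: moving the branch points.} Let $e=(e_1,\dots,e_{mN})$ be the visible branch points. By Theorem~\ref{nondeg}, $\mathcal P$ is a local diffeomorphism at points arbitrarily near $(e,\beta)$. So there are points $(\tilde e,\tilde\beta)$ arbitrarily near $(e,\beta)$ with rational periods. By this we mean that on $\Z^2$ each $\kappa_a$ takes values in $2\pi\mathbb Q$, and $q(1)$ in the rational span of the unit lattice of $\ft$. That span meets $\fa=(\tau-1)\ft$ in a dense set, since $\tau$ preserves the lattice. Write $\tilde\beta=\tilde\gamma\tilde A$ with $\tilde A$ near $A$, and with $\tilde\gamma=\gamma$ in case (a).

We realise $(\tilde e,\tilde A)$ by $\tilde X=X+Z$. Take polynomials $Z\in\mathcal X$ such that
\begin{itemize}
\item[--] $Z(0)\in\Ad C(0)\,\fc$ and $Z'(0)=0$;
\item[--] $Z$ vanishes to second order at the other zeros of $\varphi$.
\end{itemize}
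By interpolation, there is a finite-dimensional space of such $Z$ on which $Z(0)$ and $Z(e_1),\dots,Z(e_{mN})$ can be prescribed independently. To first order, $e_a$ moves by
$$-\,d\Delta_{X(e_a)}(Z(e_a))\big/(\Delta\circ X)'(e_a),$$
and $d\Delta_{X(e_a)}\ne0$. By the implicit function theorem, some small $Z$ gives $\tilde X(0)=\Ad C(0)\tilde A$ and moves $e$ to $\tilde e$.

The apparent points persist, with the same order of vanishing of $\Delta$. By Rouch\'e's theorem there are no new zeros. So $\tilde X$ is tame, and it has a nearby cut system with the same labels. The invisible arcs have $\kappa_a=0$. Hence the period conditions of Proposition~\ref{close} hold on some integer multiple of the lattice $\tilde\gamma(\Z^2)$.

\medskip\noindent{\em Step 4: restoring reality.} On $S^1$ the element $X(\la)$ is regular semisimple and $\tilde X(\la)$ is close to it. The splitting, applied at each point of $S^1$, gives $g\in\Lambda$ close to $1$ such that $\Ad g$ carries the centraliser of $X$ to that of $\tilde X$.

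Factor $g^{-1}=Fb$ as in Theorem~\ref{DPW}. The centraliser of $\Ad(b)\tilde X$ is the image of that of $X$ under $\Ad(bg)=\Ad F^{-1}$, so it is invariant under conjugation. Moreover $b$ is close to $1$ on $\overline D$. Thus $f_0=f^{\Ad(b)\tilde X}$ is close to $f$. Propositions~\ref{close} and \ref{moduli}, with Theorem~\ref{DPW}(2), give the remaining assertions. \done

Deformations by isometries and translations form a space of bounded dimension. So for large $n$, a subfamily of the $f_p$ shows that $f_0$ has any prescribed number of moduli.

\section{Harmonic and Conformal Maps}\label{sec:conf}

\subsection{Symmetric spaces and groups}

\pf{Proof of Theorem~\ref{A}} Here $k=2$. Choose a potential for $f$ with $\mu_{-1}$ constant. By Lemma~\ref{stab}, a small change of this constant changes $f$ only slightly.

For the first statement, make $\mu_{-1}$ generic and apply Theorem~\ref{main}(a) with $\gamma(\Z^2)=\Gamma$.

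For the second, $\mu_{-1}$ lies in the null cone of $\fp^\C$, which is irreducible since $\dim\fp\ge3$. This cone contains a generic element, namely $u+iu'$ where $u,u'\in\fa$ are orthonormal and $u$ is generic. So generic elements are dense in the cone, and we apply Theorem~\ref{main}(b). The resulting maps have $f_z$ null and nowhere zero, so they are conformal immersions.

For the third, the action of $K^\C$ on $\fp^\C$ is the adjoint action of the complexified group $M^\C$, and $\mu_{-1}(z)$ has constant invariants. Its semisimple part is a holomorphic map into a single orbit. So after a gauge
$$\mu_{-1}=S+\nu(z),$$
with $S$ constant and $\nu(z)$ nilpotent in the centraliser $\fl$ of $S$. Off a discrete set, $\nu(z)$ lies in one nilpotent orbit of $\fl$. Its Jacobson--Morozov parabolic is then a meromorphic map from $\Omega$ to a flag variety, and so extends holomorphically to $\Omega$. After a further gauge this parabolic is constant, and $\nu(z)$ lies in its nilradical for all $z$.

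Choose a Cartan subalgebra of the parabolic; it contains $S$. Replace $S$ by a nearby regular element $\tilde S$ of this subalgebra. If $f$ is conformal then $S$ is null, and in rank at least two we can take $\tilde S$ null as well. Now $\tilde S+\nu(z)$ is conjugate to $\tilde S$ for every $z$. So $f$ is a limit of maps of constant type, to which the first two statements apply. \done

\subsection{Rank one}

\pf{Proof of Theorem~\ref{B}} In each case we use a standard primitive lift; see \cite{Bu} for $S^n$ and $\C P^n$, and \cite{BPW,CW} for $S^6$. We check that its derivative lies in the orbit of an element $A_0$ such that $[A_0,\bar A_0]=0$ and the centraliser of $A_0$ is
$$\C A_0\oplus\C\bar A_0\oplus\fm^\C,\qquad\fm\subseteq\fk .$$
Then (II) holds with $\fc=\C A_0$.

\medskip\noindent{\em Spheres.} Let $G=SO(n+1)$ and $k=4$. Let $\tau$ be conjugation by $\operatorname{diag}(1,R,-I_{n-2})$, where $R$ is a plane rotation through a right angle. Up to a finite cover, $G/K$ is the space of oriented tangent planes of $S^n$. An element of $\g_{-1}$ acts cyclically,
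$$\C f\to\C f_z\to(\text{normal space})^\C\to\C f_{\bar z}\to\C f,$$
and is determined by its first two components $(a,u)\in\C\times\C^{n-2}$. The Gauss lift of a conformal minimal immersion is primitive, and primitive maps with $a\neq0$ project to conformal minimal immersions.

The function $(f_{zz},f_{zz})$ is a constant multiple of $a^2(u,u)$. Each component of a non-zero level set of $a^2(u,u)$ lies in one orbit. That orbit contains a multiple $A_0$ of the normal matrix given by the Clifford torus in $S^3$. The eigenvalues of $A_0$ are $\pm c,\pm ic$ and $0$, the last with multiplicity $n-3$. So its centraliser has the required form, with $\fm=\mathfrak{so}(n-3)$.

\medskip\noindent{\em Complex projective spaces.} Let $G=SU(n+1)$ and $k=3$, and let $\tau$ be conjugation by $\operatorname{diag}(1,\omega^{-1},\omega^{-2}I_{n-1})$. The lift is the orthogonal decomposition $L_0\oplus L_1\oplus L_2$, where $L_0$ is the line $f$ and $L_0\oplus L_1$ is spanned by $L_0$ and its $z$-derivative. An element of $\g_{-1}$ acts as $L_0\to L_1\to L_2\to L_0$, and the cubic differential is the composite of these three maps.

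Each non-zero level set of this composite is one orbit, and primitive maps with derivative in such an orbit project to conformal minimal immersions. The orbit contains a multiple $A_0$ of the cyclic permutation of the first three basis vectors, extended by zero. Its centraliser has the required form, with $\fm\cong\mathfrak u(n-2)$.

\medskip\noindent{\em Almost complex curves.} Let $G=G_2$ and $k=6$, and let $\tau$ be the Coxeter automorphism, so that $K$ is a maximal torus. The space $\g_{-1}$ has coordinates $a,b,c$ along the short simple root, the long simple root and the lowest root. The function $(f_{zzz},f_{zzz})$ is a constant multiple of $a^3b^2c$.

Each non-zero level set of $a^3b^2c$ is one orbit of cyclic elements, and primitive maps with derivative in such an orbit project to almost complex immersions. The orbit contains a normal element $A_0$. Cyclic elements are regular semisimple and $G_2$ has rank two, so $\fm=0$.

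\medskip
In each case we apply Theorem~\ref{main}(b) to the lift and project. The lift is a smooth function of the 2-jet of the projected immersion, so the projected family still has injective derivative. \done

\subsection{Full tori}

\pf{Proof of Corollary~\ref{Cor}} A harmonic map is real-analytic. It is full if and only if its covariant derivatives at one point generate the tangent space as a Lie triple system, and this is an open condition on a finite jet. So it suffices to find in each case one full map of a small disc to which Theorem~\ref{A} or Theorem~\ref{B} applies.

For the first two statements take a generic $A\in\fa^\C$, null in the second. The span of its orbit contains $[\fk^\C,A]$, which is the orthogonal complement of $\fa^\C$ in $\fp^\C$. The orthogonal complement of the span is therefore an invariant subspace of $\fa^\C$. For $u$ in it, $[\fk^\C,u]$ is both contained in and orthogonal to $\fa^\C$, so $u=0$. Thus the orbit spans $\fp^\C$.

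Choose a holomorphic curve $A(z)$ in the orbit that spans $\fp^\C$, and let $f$ have potential $A(z)/\la$. Suppose that $f$ lay in a totally geodesic submanifold with tangent space $\fp'$ at $f(0)$. Then $F$ could be chosen in the subgroup with Lie algebra $\fp'+[\fp',\fp']$. Near $z=0$, the frame $\Psi$ is the normalised negative Birkhoff factor of $F$, so it would lie in the complexification of this subgroup. Hence $A(z)\in\fp'^{\,\C}$, and $\fp'=\fp$. So $f$ is full.

For the third statement, recall that a real-analytic curve with an analytic field of tangent planes extends to a minimal surface, by the Cauchy--Kovalevskaya theorem. Take such data on the Clifford torus in $S^3\subseteq S^n$ or $\C P^2\subseteq\C P^n$, and perturb them so that the curve is full. The differential remains non-zero, and we choose a local coordinate in which it is constant.

For the fourth, take a piece of a linearly full almost complex curve that is not isotropic. These are the curves of type II in \cite{BVW}, and they arise from generic local solutions of the $G_2$ Toda equations \cite{BPW}. Again we choose a coordinate in which the differential is a non-zero constant.

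In the last two cases the approximating tori have non-zero differential, so they are not isotropic. \done

\end{document}
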